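# Local exact controllability to all trajectories of the Boussinesq system by one localized heat source

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Boussinesq system in a smooth bounded domain of $\mathbb R^2$ or $\mathbb R^3$, with Dirichlet conditions, is locally exactly controllable to every strong trajectory by one smooth scalar control. The control acts only in the temperature equation, on an arbitrary open set and during an arbitrary time. The same proof gives local exact controllability to every strong trajectory of the Navier–Stokes system by a force of one fixed direction. The linearized systems need not be controllable. We generate the missing forces as Reynolds stresses of small, rapidly oscillating flows.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\in\{2,3\}$, be a bounded connected open set with $C^\infty$ boundary $\Gamma$. Let $\omega\subset\Omega$ be nonempty and open, let $T>0$, and put $Q=\Omega\times(0,T)$. We consider

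$$
\begin{cases}
y_t-\Delta y+(y\cdot\nabla)y+\nabla p=\theta\,\mathbf e_N+f,\qquad \nabla\cdot y=0&\text{in }Q,\\
\theta_t-\Delta\theta+y\cdot\nabla\theta=f_0+v\mathbf 1_\omega&\text{in }Q,\\
y=0,\quad\theta=0&\text{on }\Gamma\times(0,T),\\
(y,\theta)(0)=(y^0,\theta^0).
\end{cases}\tag{1.1}
$$

The forces $f,f_0\in C^\infty(\overline Q)$ are given and may vanish. The scalar $v$ is the only control.

Let $H$ and $V$ be the usual spaces of divergence-free fields. Put $\mathbb H=H\times L^2(\Omega)$ and $\mathbb V=V\times H_0^1(\Omega)$, with the $L^2$ and $H^1$ norms. A *strong solution* on an interval $I$ is a solution in

$$X(I)=L^2(I;\mathbb V\cap H^2)\cap H^1(I;\mathbb H),\qquad \|U\|_X=\sup_I\|U\|_{\mathbb V}+\|U\|_{L^2H^2}+\|U_t\|_{L^2L^2}.$$

### Previous results

- Guerrero [13] proved local exact controllability to trajectories with $N+1$ scalar controls. Fernández-Cara, Guerrero, Imanuvilov and Puel [10] used $N-1$ controls, under a geometric condition which requires $\overline\omega$ to meet $\Gamma$.
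- Carreño [4] used $N-1$ controls in an arbitrary $\omega$, for unforced targets $(0,\bar\theta)$. Such targets satisfy $\nabla\bar p=\bar\theta\mathbf e_N$, hence $\partial_1\bar\theta=0$, and the Dirichlet condition gives $\bar\theta=0$. So this is a null controllability theorem. Remark 2 of [4] asks whether targets with $\bar y\ne0$ can be reached, and notes that this was open even for Navier–Stokes.
- Hernández-Santamaría [15] recently obtained local null controllability with the same $N-1$ controls and cost $Ce^{C/T}$.
- For Navier–Stokes in an arbitrary $\omega$, local null controllability is due to Carreño and Guerrero [5] with $N-1$ controls, and to Coron and Lissy [8] with one control in dimension three. The latter proof is computer-assisted.
- Nersesyan and Rissel [18] and Rissel [19] proved global *approximate* controllability through the temperature, in a two-dimensional torus and channel.

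### New results

**Theorem 1.** *Let $(\bar y,\bar\theta)$ be any strong solution of (1.1) on $(0,T)$ with $v=0$. Let $k\in\mathbb N$ and $0<\gamma<1/2$. If $\bar y\equiv0$, the value $\gamma=1/2$ is also allowed. There exist $\delta,C>0$ with the following property. If $(y^0,\theta^0)\in\mathbb V$ and*
$$\varepsilon:=\|(y^0,\theta^0)-(\bar y,\bar\theta)(0)\|_{\mathbb V}\le\delta,$$
*then there is $v\in C_c^\infty(\omega\times(0,T))$ such that (1.1) has a strong solution with*
$$y(T)=\bar y(T),\qquad\theta(T)=\bar\theta(T),\qquad\|v\|_{C^k}\le C\varepsilon^\gamma .$$

**Theorem 2.** *Let $\mathbf e\in\mathbb R^N$ be any unit vector. The same statement holds, with $V$ in place of $\mathbb V$, for*
$$y_t-\Delta y+(y\cdot\nabla)y+\nabla p=f+v\mathbf 1_\omega\,\mathbf e,\qquad\nabla\cdot y=0,\qquad y|_\Gamma=0 .$$

Compared with [4, 15], Theorem 1 allows every target trajectory, and in dimension three it removes the remaining velocity control. Compared with [10], it removes that control and the geometric condition. Theorem 2 extends the theorem of [8] from the zero target to all trajectories, by an independent proof that needs no computer. Both cases of the question in [4] are thus answered positively. To our knowledge, neither theorem was known.

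Our cost is Hölder in $\varepsilon$, whereas that of [15] is linear. With one control in dimension three this is unavoidable.

**Proposition 3.** *Let $f=0$ and $f_0=0$.*

*(a) Let $\Omega$ be the unit ball of $\mathbb R^3$. There are $\varphi_0\in V$ and $c>0$ such that, for small $\varepsilon>0$, every $v$ which steers a strong solution from $(\varepsilon\varphi_0,0)$ to zero satisfies $\|v\|_{L^2}\ge c\varepsilon^{1/2}$. This holds even if $\omega=\Omega$.*

*(b) In any domain, if $v=0$ and $\theta^0\neq0$, no control in the velocity equation steers a strong solution to zero.*

So the temperature is the only equation in which a single control can work for all targets, and the exponent $1/2$ is optimal for $N=3$. We do not claim that the exponent is optimal for $N=2$.

### Method and credit

We first control the linearized system approximately, using an additional fictitious force $\operatorname{div}R$ with $R$ symmetric. We then produce this force by the quadratic interaction of oscillating flows of size about $\varepsilon^{1/2}$. This reduces the distance to the target, and we iterate on shrinking time intervals.

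Fictitious controls in divergence form appear in [8]. Producing a stress by oscillations is the basic step of convex integration [9], and is related to the method of Agrachev and Sarychev [1]. Power series expansions for PDE control go back to Coron and Crépeau [6], and Beauchard and Marbach [3] used them to recover infinitely many directions. The time iteration is in the spirit of Lebeau and Robbiano [16]; see also [17]. Our Carleman argument uses the weight of Fursikov and Imanuvilov [11], and it absorbs boundary terms by parabolic regularity as in [4, 7, 14].

## 2. Setting and standard facts

Fix $T_0\le1$, a unit vector $\mathbf e$, a number $\beta\in\{0,1\}$, and
$$\bar U=(\bar y,\bar\theta)\in C^\infty(\overline\Omega\times[0,T_0]),\qquad\nabla\cdot\bar y=0.$$
For $U=(u,\vartheta)$ define
$$B(U,U')=(u\cdot\nabla)U',\qquad LU=B(\bar U,U)+B(U,\bar U)-(\beta\vartheta\mathbf e,0).$$
Let $\mathbb P$ be the orthogonal projection of $L^2$ onto $\mathbb H$, and let $A=-\mathbb P\Delta$. We study the system with two scalar controls
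$$U_t+AU+\mathbb P\big(LU+B(U,U)\big)=\mathbb P(g\mathbf e,h),\qquad U(0)=U_0.\tag{2.1}$$

**Theorem 4.** *Let $m>1$, $k\in\mathbb N$ and $0<\gamma<1/2$. There is $C>0$ such that, if $0<T\le T_0$ and $\varepsilon:=\|U_0\|_{\mathbb V}\le e^{-C/T^m}$, there are $g,h\in C_c^\infty(\omega\times(0,T))$ and a strong solution of (2.1) with*
$$U(T)=0,\qquad\|U\|_X\le C\varepsilon^{1/3},\qquad\|(g,h)\|_{C^k}\le\varepsilon^\gamma .$$
*If $\bar y\equiv0$, the last bound can be replaced by $e^{C/T^m}\varepsilon^{1/2}$.*

Theorems 1 and 2 are deduced from this in Section 5.

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\Omega)$. The $C^k$ norm is the largest supremum of a space-time derivative of order at most $k$. Constants may depend on $\Omega,\omega,\bar U,m$. They never depend on the subinterval of $[0,T_0]$ under consideration, so all statements can be translated in time.

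Since $H^2\subset L^\infty$,
$$\|B(U,U')\|_{L^2L^2}\le C\|U\|_X\|U'\|_X.\tag{2.2}$$

We say that $Z$ *solves the linear system with force $F$* if $Z_t+AZ+\mathbb PLZ=\mathbb PF$. The usual energy estimates and Stokes regularity [20] give well-posedness and
$$\|Z\|_X\le C\big(\|Z(0)\|_{\mathbb V}+\|F\|_{L^2L^2}\big).\tag{2.3}$$
If $F=0$, they also give
$$\|Z(t)\|+t^{1/2}\|Z(t)\|_{\mathbb V}\le C\|Z(0)\|.\tag{2.4}$$

Put $D\varphi=\nabla\varphi+(\nabla\varphi)^{\mathsf T}$. For $\Phi=(\varphi,\psi)$, integration by parts shows that the adjoint of $L$ on $\mathbb V$ is
$$L^*\Phi=\big(-(D\varphi)\bar y+\psi\nabla\bar\theta,\ -\bar y\cdot\nabla\psi-\beta\,\mathbf e\cdot\varphi\big).$$
Estimate (2.3) also holds backward in time for
$$-\Psi_t+A\Psi+\mathbb PL^*\Psi=\mathbb PG.\tag{2.5}$$

An *adjoint solution* is a solution $\Phi$ of (2.5) with $G=0$ and final value in $\mathbb H$. If $Z$ solves the linear system with force $F$, then
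$$\langle Z(t),\Phi(t)\rangle=\langle Z(0),\Phi(0)\rangle+\int_0^t\langle F,\Phi\rangle.\tag{2.6}$$

We use the parabolic norms
$$\|F\|_{(j)}^2=\sum_{i=0}^j\|\partial_t^iF\|^2_{L^2H^{2j-2i}}.$$

**Lemma 5.** *(a) If $\Psi$ solves (2.5), and $\Psi$ and $G$ vanish near the final time, then $\|\Psi\|_{(j+1)}\le C_j\|G\|_{(j)}$.*

*(b) An adjoint solution on $[0,t_2]$ satisfies $\|\Phi(0)\|\le C\|\Phi(t)\|$ for all $t$. For $0<t_1<t_2$ it satisfies*
$$\|\Phi\|_{C^k(\overline\Omega\times[0,t_1])}\le C_k(t_2-t_1)^{-n_k}\|\Phi(t_2)\|_{\mathbb V'},\tag{2.7}$$
*where $n_k$ depends only on $k$.*

*Proof.* (a) The case $j=0$ is the backward form of (2.3). Let $j\geq 1$. The derivative $\Psi_t$ solves (2.5) with right side $G_t-(\partial_tL^*)\Psi$, so induction gives $\|\Psi_t\|_{(j)}\le C\|G\|_{(j)}$. Now use elliptic regularity twice in $A\Psi=\Psi_t+\mathbb P(G-L^*\Psi)$. It bounds $\Psi$ first in $L^2H^{2j+1}$ and then in $L^2H^{2j+2}$.

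(b) By (2.4) and (2.6), we have the first claim, and also $\|\Phi(t)\|\le C(t_2-t)^{-1/2}\|\Phi(t_2)\|_{\mathbb V'}$. Take time cutoffs $\chi_j$ at scale $t_2-t_1$ which equal $1$ on $[0,t_1]$, vanish after $(t_1+t_2)/2$, and satisfy $\chi_j=1$ on $\operatorname{supp}\chi_{j+1}$. Part (a) gives
$$\|\chi_{j+1}\Phi\|_{(j+1)}\le C_j(t_2-t_1)^{-j-1}\|\chi_j\Phi\|_{(j)}.$$
Iteration and Sobolev embedding give (2.7). ∎

**Convention.** Fix $m>1$ and balls $\omega_0\Subset\omega_1\Subset\omega$. We use parameters $\tau,s$ with
$$0<2\tau\le T_0,\qquad s\ge C_*\tau^{-m},\tag{2.8}$$
where $C_*$ is large and may be increased from one statement to the next. In particular $\tau^{-1}\le s^{1/m}$. Hence any given factor $C\tau^{-n}s^n$ is at most $e^s$ once $C_*$ is large enough.

## 3. Observability through the strain

Define the observation
$$\mathcal O\Phi=(D\varphi,\ \mathbf e\cdot\varphi,\ \psi).$$

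**Proposition 6.** *There are $c_1,C_*>0$ such that, under (2.8), every adjoint solution on $[0,2\tau]$ satisfies*
$$\|\Phi(0)\|\le e^{c_1s}\|\mathcal O\Phi\|_{L^2(\omega_0\times(\tau/4,3\tau/4))}+e^{-s}\|\Phi(2\tau)\|_{\mathbb V'}.\tag{3.1}$$

The strain $D\varphi$ does not see rigid motions. We will subtract a rigid motion and recover it from a boundary term with a favourable sign.

### 3.1. A Carleman estimate without boundary conditions

By [11] there is $\eta\in C^\infty(\overline\Omega)$ with $\eta>0$ in $\Omega$, $\eta=0$ on $\Gamma$, and $\nabla\eta\ne0$ on $\overline\Omega\setminus\omega_0$. For $\ell>0$ set
$$\alpha=e^{\ell\eta}-1,\qquad\mu=\ell^2e^{\ell\eta}|\nabla\eta|^2.$$
We have $\nabla^2\alpha=e^{\ell\eta}(\ell^2\nabla\eta\otimes\nabla\eta+\ell\nabla^2\eta)$. We can therefore fix $\ell$ so large that, for some $c>0$,
$$2\nabla^2\alpha+\mu I\ge cI,\qquad2\nabla^2\alpha(\nabla\alpha,\nabla\alpha)-\mu|\nabla\alpha|^2\ge c\qquad\text{on }\overline\Omega\setminus\omega_0.\tag{3.2}$$
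On $\Gamma$ we have $\alpha=0$ and $\nu:=-\partial_n\alpha=|\nabla\alpha|>0$.

Put $C_0=1+\max\alpha$ and $\Sigma=\Gamma\times(0,\tau)$, and let $\nabla_\Gamma$ be the tangential gradient. Unmarked double integrals are over $\Omega\times(0,\tau)$. Define
$$\mathcal I(u)=\iint e^{2s\alpha}\big(s^3|u|^2+s|\nabla u|^2\big)+s^3\iint_\Sigma|u|^2.$$

**Lemma 7.** *There are $c_0,s_*,C>0$, independent of $\tau$, with the following property. Let $s\ge s_*$, and let $a=a(t)$ satisfy $|a|\le c_0s^2$ and $|a'|\le c_0s^3$. Then every $u\in C^\infty(\overline\Omega\times[0,\tau])$ which vanishes near $t=0$ and $t=\tau$ satisfies*
$$\begin{aligned}\mathcal I(u)\le C\Big(&\iint e^{2s\alpha}|(\partial_t+\Delta+a)u|^2+e^{2C_0s}\|u\|^2_{L^2H^1(\omega_0)}\\&+\iint_\Sigma\big(s|\nabla_\Gamma u|^2+s^{-1}|u_t|^2\big)\Big)\end{aligned}\tag{3.3}$$
*and*
$$\mathcal I(u)\le C\Big(\iint e^{2s\alpha}|\Delta u|^2+e^{2C_0s}\|u\|^2_{L^2H^1(\omega_0)}+s\iint_\Sigma|\nabla_\Gamma u|^2\Big).\tag{3.4}$$

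*Proof.* Let $z=e^{s\alpha}u$ and $\mu_1=\Delta\alpha+\mu$. Set
$$P_1z=\Delta z+(s^2|\nabla\alpha|^2+a)z,\qquad P_2z=z_t-2s\nabla\alpha\cdot\nabla z-s\mu_1z .$$
Then $P_1z+P_2z=e^{s\alpha}(\partial_t+\Delta+a)u-s\mu z$, so
$$\iint P_1z\,P_2z\le\iint e^{2s\alpha}|(\partial_t+\Delta+a)u|^2+Cs^2\iint z^2.\tag{3.5}$$
Integration by parts gives
$$\begin{aligned}
\iint P_1z\,P_2z={}&s\iint\big(2\nabla^2\alpha(\nabla z,\nabla z)+\mu|\nabla z|^2\big)\\
&+s^3\iint\big(2\nabla^2\alpha(\nabla\alpha,\nabla\alpha)-\mu|\nabla\alpha|^2\big)z^2\\
&+\iint\big(sz\nabla\mu_1\cdot\nabla z-\tfrac12a'z^2-sa\mu z^2\big)\\
&+\iint_\Sigma\big(s\nu|\partial_nz|^2+s^3\nu^3z^2+sa\nu z^2-s\nu|\nabla_\Gamma z|^2+(z_t-s\mu_1z)\partial_nz\big).
\end{aligned}$$

Take $c_0$ small and $s_*$ large. By (3.2), the first three lines together are at least
$$c'\iint(s^3z^2+s|\nabla z|^2)-C\iint_{\omega_0\times(0,\tau)}(s^3z^2+s|\nabla z|^2)$$
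for some $c'>0$. By Young's inequality, the last line is at least
$$c's^3\iint_\Sigma z^2-C\iint_\Sigma(s|\nabla_\Gamma z|^2+s^{-1}z_t^2).$$
Insert these bounds in (3.5) and absorb its last term. Since $z=u$ on $\Sigma$ and $e^{s\alpha}\nabla u=\nabla z-sz\nabla\alpha$, we get (3.3). The same computation without the terms $z_t$ and $az$ gives (3.4). ∎

### 3.2. Proof of Proposition 6

**Step 1: localization in time.** Fix $K=64(C_0+2)$. Take $\chi\in C_c^\infty((1/4,3/4);[0,1])$ with $\chi=1$ on $[3/8,5/8]$. On $[0,\tau]$ set
$$\rho(t)=\chi(t/\tau)e^{-Ks(t/\tau-1/2)^2},\qquad a(t)=\frac{2Ks}{\tau}\Big(\frac t\tau-\frac12\Big),$$
$$\Psi=\rho\Phi=(\tilde\varphi,\tilde\psi),\qquad G=(\rho'+a\rho)\Phi=(G_1,G_2).$$
Then $|a|\le Ks/\tau$ and $a'=2Ks/\tau^2$. Since $s\tau\ge C_*$, Lemma 7 applies. For some pressure $\pi$,
$$(\partial_t+\Delta+a)\Psi=L^*\Psi+(\nabla\pi,0)+G.\tag{3.6}$$

Since $m>1$, we can fix an integer $i\geq 1$ such that
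$$2-2i+(2i+2)/m\le-1.\tag{3.7}$$
The function $\rho'+a\rho$ is supported where $|t/\tau-1/2|\ge1/8$. Hence (2.7) gives
$$\|G\|_{(i+1)}\le Cs^Ce^{-(C_0+2)s}\|\Phi(2\tau)\|_{\mathbb V'}.\tag{3.8}$$
Put
$$o(t)=\|\mathcal O\Psi(t)\|_{H^1(\omega_0)},\qquad\mathcal N=e^{2C_0s}\Big(\int_0^\tau o(t)^2\,dt+\|G\|_{(i+1)}^2\Big).$$

**Step 2: subtraction of a rigid motion.** In both dimensions write $(\operatorname{curl}\varphi)_{jl}=\partial_j\varphi_l-\partial_l\varphi_j$. Fix $\chi_0\in C_c^\infty(\omega_0)$ with integral $1$. There is a unique field $r(x,t)=r_0(t)+M(t)x$, with $M$ antisymmetric, such that
$$\hat\varphi:=\tilde\varphi-r\quad\text{and}\quad\zeta:=\operatorname{curl}\hat\varphi\qquad\text{satisfy}\qquad\int\chi_0\hat\varphi\,dx=0,\quad\int\chi_0\zeta\,dx=0.$$
We have
$$D\hat\varphi=D\tilde\varphi,\qquad\zeta=\operatorname{curl}\tilde\varphi-\int\chi_0\operatorname{curl}\tilde\varphi\,dx,\qquad\Delta\hat\varphi_l=\sum_j\partial_j\zeta_{jl}.\tag{3.9}$$

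Korn's inequality gives $\|\hat\varphi\|_{H^1(\omega_0)}\le C\|D\tilde\varphi\|_{L^2(\omega_0)}$. Second derivatives of a field are linear combinations of first derivatives of its strain. Also, $\mathbf e\cdot r=\mathbf e\cdot\tilde\varphi-\mathbf e\cdot\hat\varphi$ is affine in $x$, so it is controlled on $\Omega$ by its $L^2(\omega_0)$ norm. Therefore
$$\|\hat\varphi(t)\|_{H^2(\omega_0)}+\|\mathbf e\cdot r(t)\|_{L^\infty(\Omega)}\le Co(t).\tag{3.10}$$

On $\Gamma$ we have $\hat\varphi=-r$. An affine map that vanishes on $\Gamma$ is zero, so equivalence of norms in finite dimension gives
$$\|r(t)\|_{C^1(\overline\Omega)}\le C\|\hat\varphi(t)\|_{L^2(\Gamma)}.\tag{3.11}$$
Set $\mathcal J=\mathcal I(\hat\varphi)+\mathcal I(\zeta)+\mathcal I(\tilde\psi)$. From (3.11) and $\alpha\ge0$ we get
$$s^3\|\Psi\|_{(0)}^2\le C\mathcal J.\tag{3.12}$$

**Step 3: the Carleman estimates.** Taking the curl in (3.6) gives
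$$(\partial_t+\Delta+a)\operatorname{curl}\tilde\varphi=F:=\operatorname{curl}\big(-(D\tilde\varphi)\bar y+\tilde\psi\nabla\bar\theta+G_1\big).$$
Since $\partial_j(D\tilde\varphi)_{ln}-\partial_l(D\tilde\varphi)_{jn}=\partial_n\zeta_{jl}$, we have
$$|F|\le C\big(|\nabla\zeta|+|\nabla\hat\varphi|+|\nabla\tilde\psi|+|\nabla G|\big).$$
By (3.9),
$$(\partial_t+\Delta+a)\zeta=F-\int\big(\chi_0F+\nabla\chi_0\cdot\nabla\zeta\big)\,dx.$$
By (3.10), the last integral is bounded by $C(o(t)+\|G(t)\|_{H^1})$. The temperature component of (3.6) reads
$$(\partial_t+\Delta+a)\tilde\psi=-\bar y\cdot\nabla\tilde\psi-\beta\,\mathbf e\cdot\hat\varphi-\beta\,\mathbf e\cdot r+G_2.$$

Apply (3.3) to $\zeta$ and $\tilde\psi$, and apply (3.4) to $\hat\varphi$. The terms on the right sides are bounded as follows.

- The local terms, and the terms containing $G$, $o(t)$ or $\mathbf e\cdot r$, are at most $C\mathcal N$, by (3.10).
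- By (3.9), the other interior terms are at most
$$C\iint e^{2s\alpha}\big(|\nabla\zeta|^2+|\nabla\hat\varphi|^2+|\hat\varphi|^2+|\nabla\tilde\psi|^2\big)\le Cs^{-1}\mathcal J.$$
- The boundary terms of $\tilde\psi$ vanish. The boundary term of $\hat\varphi$ is at most $Cs^{-2}\mathcal J$, by (3.11).

For large $s$ we obtain
$$\mathcal J\le C\mathcal N+C\mathcal B,\qquad\mathcal B:=\iint_\Sigma\big(s|\nabla_\Gamma\zeta|^2+s^{-1}|\zeta_t|^2\big).\tag{3.13}$$

**Step 4: the boundary term.** Use Sobolev interpolation on $\Gamma$ and in time, and then the trace theorem. For every $\delta>0$ this gives
$$\begin{aligned}\mathcal B&\le\delta s^3\|\zeta\|^2_{L^2(\Sigma)}+C_\delta s^{3-4i}\big(\|\zeta\|^2_{L^2H^{2i}(\Gamma)}+\|\partial_t^i\zeta\|^2_{L^2(\Sigma)}\big)\\&\le\delta\mathcal J+C_\delta s^{3-4i}\|\Psi\|^2_{(i+1)}.\end{aligned}$$

By (3.6), $\Psi$ solves (2.5) with right side $a\Psi-G$. Since $a$ is affine, Lemma 5(a) gives
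$$\|\Psi\|_{(j+1)}\le C_j\big((s/\tau)\|\Psi\|_{(j)}+(s/\tau)^2\|\Psi\|_{(j-1)}+\|G\|_{(j)}\big),$$
where the middle term is absent for $j=0$. By induction,
$$\|\Psi\|_{(i+1)}\le C(s/\tau)^{i+1}\big(\|\Psi\|_{(0)}+\|G\|_{(i+1)}\big).$$
Condition (3.7) and $\tau^{-1}\le s^{1/m}$ imply $s^{3-4i}(s/\tau)^{2i+2}\le s^2$. With (3.12), we obtain
$$\mathcal B\le(\delta+C_\delta s^{-1})\mathcal J+C_\delta\mathcal N.$$
Choose $\delta$ small and then $C_*$ large. Then (3.13) gives $\mathcal J\le C\mathcal N$.

**Step 5: conclusion.** We have $\int\rho^2\ge c\tau s^{-1/2}\ge cs^{-2}$. By Lemma 5(b) and (3.12),
$$\|\Phi(0)\|^2\le Cs^2\|\Psi\|_{(0)}^2\le C\mathcal N.$$
To bound $\mathcal N$, use (3.8) and the interpolation inequality
$$\|\mathcal O\Phi\|_{H^1(\omega_0)}\le Ce^{(C_0+2)s}\|\mathcal O\Phi\|_{L^2(\omega_0)}+Ce^{-(C_0+2)s}\|\mathcal O\Phi\|_{H^2(\omega_0)}.$$
Estimating the $H^2$ norm by (2.7), we find
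$$\|\Phi(0)\|\le Ce^{(2C_0+2)s}\|\mathcal O\Phi\|_{L^2(\omega_0\times(\tau/4,3\tau/4))}+Cs^Ce^{-2s}\|\Phi(2\tau)\|_{\mathbb V'}.$$
This gives (3.1) with $c_1=2C_0+3$. ∎

### 3.3. A fictitious stress control

From now on,
$$\Lambda=e^{(c_1+2)s},\qquad b=6(c_1+2),\qquad\lambda=\Lambda^6=e^{bs}.$$

**Corollary 8.** *Assume (2.8) and $\|U_0\|_{\mathbb V}\le\varepsilon$. There is a smooth triple $\mathcal F=(R,g_0,h_0)$, supported in $\omega_1\times[\tau/5,4\tau/5]$, where $R$ is a symmetric matrix field, such that*
$$\|\mathcal F\|_{C^p}\le C_p\,\varepsilon\Lambda^{p+3}\qquad(p\ge0)\tag{3.14}$$
*and, for every adjoint solution on $[0,2\tau]$,*
$$\Big|\langle U_0,\Phi(0)\rangle+\iint\big(R:D\varphi+g_0\,\mathbf e\cdot\varphi+h_0\psi\big)\Big|\le2\varepsilon e^{-s}\|\Phi(2\tau)\|_{\mathbb V'}.\tag{3.15}$$

*Proof.* The linear functional $(\mathcal O\Phi,\Phi(2\tau))\mapsto\langle U_0,\Phi(0)\rangle$ is bounded by $\varepsilon$ times the right side of (3.1). Extend it to $L^2\times\mathbb V'$ by the Hahn–Banach theorem. We obtain a triple $\mathcal F_0$, vanishing outside $\omega_0\times(\tau/4,3\tau/4)$, with $\|\mathcal F_0\|_{L^2}\le\varepsilon e^{c_1s}$. It satisfies (3.15) without the factor $2$.

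Let $\mathcal F$ be its mollification in $\mathbb R^{N+1}$ at scale $\Lambda^{-1}$. The support condition holds for large $C_*$, and (3.14) follows from $(N+1)/2\le2$. Mollification changes the integral in (3.15) by at most
$$C\varepsilon e^{c_1s}\Lambda^{-1}\|\Phi\|_{C^2(\overline\Omega\times[0,\tau])}\le C\tau^{-n_2}\varepsilon e^{-2s}\|\Phi(2\tau)\|_{\mathbb V'}\le\varepsilon e^{-s}\|\Phi(2\tau)\|_{\mathbb V'}.\qquad∎$$

## 4. One step of the construction

**Lemma 9.** *There are unit vectors $d_j$ and vectors $\xi_j$, $1\le j\le N^2$, such that the matrices $d_j\otimes d_j$ span the symmetric matrices and*
$$\sum_jd_j\otimes d_j=NI,\qquad|\xi_j|=j,\qquad\mathbf e-\frac{(\mathbf e\cdot\xi_j)\xi_j}{|\xi_j|^2}=(\mathbf e\cdot d_j)d_j\ne0.$$

*Proof.* Choose an orthonormal basis $(\mathbf f_i)$ in which $\mathbf e$ is proportional to $(1,2)$ or to $(1,2,3)$. Let the $d_j$ be the vectors $\mathbf f_i$ and $(\mathbf f_i\pm\mathbf f_l)/\sqrt2$ for $i<l$. Their tensor squares span the symmetric matrices and sum to $NI$. No $d_j$ is parallel or orthogonal to $\mathbf e$. Take $\xi_j$ of length $j$ and parallel to $\mathbf e-(\mathbf e\cdot d_j)d_j$. ∎

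**Proposition 10.** *Let $k\in\mathbb N$ and $0<\kappa\le1/(30b)$. There is $C_*$ such that the following holds under (2.8). Let $\|U_0\|_{\mathbb V}\le\varepsilon$, and assume one of the following:*

*(i) $\varepsilon=e^{-s/\kappa}$;*

*(ii) $\bar y\equiv0$ and $0<\varepsilon\le e^{-s/\kappa}$.*

*Then there are $g,h\in C_c^\infty(\omega\times(0,2\tau))$ and a strong solution of (2.1) on $(0,2\tau)$ with*
$$\|U(2\tau)\|_{\mathbb V}\le\varepsilon e^{-s/2},\qquad\|U\|_X\le\varepsilon^{1/3},\qquad\|(g,h)\|_{C^k}\le\varepsilon^{1/2}e^{(k+4)bs}.$$

*Proof.* In both cases
$$\lambda\le\varepsilon^{-1/30},\tag{4.1}$$
and $\varepsilon$ is as small as we wish when $C_*$ is large. Take $(R,g_0,h_0)$ from Corollary 8.

**Step 1: amplitudes.** Write $R=\sum_jR_j\,d_j\otimes d_j$, where each $R_j$ is a fixed linear function of $R$. By (3.14), $|R_j|\le\frac12\varepsilon\Lambda^4$. Choose $\chi_1\in C_c^\infty(\omega\times(\tau/6,5\tau/6))$ equal to $1$ on $\omega_1\times[\tau/5,4\tau/5]$, with $\|\chi_1\|_{C^p}\le C_p\tau^{-p}$. Set
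$$a_j=2\chi_1\sqrt{\varepsilon\Lambda^4+R_j}.$$
These functions are smooth, and
$$\|a_j\|_{C^p}\le C_p\,\varepsilon^{1/2}\Lambda^{p+2},\qquad\frac14\sum_ja_j^2\,d_j\otimes d_j=R+N\varepsilon\Lambda^4\chi_1^2I.\tag{4.2}$$

**Step 2: the oscillating flow.** Define
$$\sigma=\frac1{\lambda^2}\sum_j\frac{a_j\cos(\lambda\xi_j\cdot x)}{|\xi_j|^2\,\mathbf e\cdot d_j},\qquad w^1=\nabla(\mathbf e\cdot\nabla\sigma)-(\Delta\sigma)\mathbf e,\qquad w^0=\sum_ja_jd_j\cos(\lambda\xi_j\cdot x).$$
The field $w^1$ is divergence-free and compactly supported. By Lemma 9, the terms of $w^1$ in which both derivatives fall on a cosine add up to $w^0$. Thus (4.2) gives
$$\|w^0\|_\infty\le C\varepsilon^{1/2}\Lambda^2,\qquad\|w^1-w^0\|_\infty+\|\nabla\sigma\|_\infty\le C\varepsilon^{1/2}\Lambda^{-3}.\tag{4.3}$$

Set
$$g_1=-(\partial_t-\Delta)\Delta\sigma,\qquad h_1=w^1\cdot\nabla\bar\theta.$$
Our controls are
$$g=g_0+g_1,\qquad h=h_0+h_1.$$
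Expanding the derivatives, we can write
$$(g_1\mathbf e,h_1)=\operatorname{Re}\sum_jF_j\,e^{\mathrm i\lambda\xi_j\cdot x},\qquad\|F_j\|_{C^p}\le C_p\,\varepsilon^{1/2}\lambda^2\Lambda^{p+2},\tag{4.4}$$
with $F_j$ supported in $\operatorname{supp}\chi_1$. Hence $\|(g_1,h_1)\|_{C^p}\le C_p\varepsilon^{1/2}\lambda^{p+3}$. Together with (3.14), this gives the required bound $\|(g,h)\|_{C^k}\le\varepsilon^{1/2}\lambda^{k+4}$.

Let $W$ solve the linear system on $(0,2\tau)$ with force $(g_1\mathbf e,h_1)$ and $W(0)=0$. By (2.3) and (4.1),
$$\|W\|_X\le C\varepsilon^{1/2}\lambda^3\le C\varepsilon^{2/5}.\tag{4.5}$$

The field $(\partial_t-\Delta)w^1-g_1\mathbf e$ is a gradient. Therefore $Z:=(w^1,0)-W$ solves the linear system with $Z(0)=0$ and force
$$\big((\bar y\cdot\nabla)w^1+(w^1\cdot\nabla)\bar y,\ 0\big).\tag{4.6}$$
Let $\Psi=(\tilde\varphi,\tilde\psi)$ solve (2.5) with $G=Z$ and $\Psi(2\tau)=0$. Duality gives
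$$\|Z\|_{L^2L^2}^2=-\iint w^1\cdot(D\tilde\varphi)\bar y.$$
Each component of $w^1$ is a combination of first derivatives of $\nabla\sigma$. One more integration by parts bounds the right side by
$$C\|\nabla\sigma\|_\infty\|\Psi\|_{L^2H^2}\le C\|\nabla\sigma\|_\infty\|Z\|_{L^2L^2}.$$
With (4.3), we conclude that
$$\|W-(w^0,0)\|_{L^2L^2}\le C\varepsilon^{1/2}\Lambda^{-3}.\tag{4.7}$$

**Step 3: the oscillating flow is negligible after time $\tau$.** We claim that
$$\|W\|_{X(\tau,2\tau)}\le C\varepsilon^2.\tag{4.8}$$
In case (ii) the force (4.6) is zero. Then $W=(w^1,0)$, which vanishes for $t\geq\tau$.

In case (i), apply (2.6) to $W$ and an arbitrary adjoint solution on $[0,\tau]$. Use (4.4), integrate by parts $p$ times in $x$, and apply (2.7) on $[0,5\tau/6]$. This gives
$$\|W(\tau)\|_{\mathbb V}\le C_p\tau^{-n_p}\varepsilon^{1/2}\lambda^{2-p}\Lambda^{p+2}=C_p\tau^{-n_p}\varepsilon^{1/2}\Lambda^{14-5p}.$$
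Fix $p$ with $\kappa(5p-15)\ge3/2$. Since $\Lambda\ge e^s=\varepsilon^{-\kappa}$, the right side is at most $C_p\tau^{-n_p}\Lambda^{-1}\varepsilon^2\le\varepsilon^2$. Now (2.3) proves (4.8).

**Step 4: the quadratic term produces the stress.** Let $Y$ solve the linear system with $Y(0)=U_0$ and force
$$(g_0\mathbf e,h_0)-\mathbf 1_{(0,\tau)}B(W,W).$$
By (2.2), (2.3), (3.14) and (4.5),
$$\|Y\|_X\le C\varepsilon^{4/5}.\tag{4.9}$$

Let $\Phi$ be an adjoint solution on $[0,2\tau]$ with $\|\Phi(2\tau)\|_{\mathbb V'}=1$. Then $\|\Phi\|_{C^2}\le C\tau^{-n_2}$ on $\overline\Omega\times[0,\tau]$. Denote the velocity component of $W$ by $w$. By (2.6) and integration by parts,
$$\langle Y(2\tau),\Phi(2\tau)\rangle=\langle U_0,\Phi(0)\rangle+\iint(g_0\,\mathbf e\cdot\varphi+h_0\psi)+\iint W\cdot(w\cdot\nabla)\Phi.\tag{4.10}$$
By (4.3) and (4.7),
$$\Big|\iint W\cdot(w\cdot\nabla)\Phi-\frac12\iint w^0\otimes w^0:D\varphi\Big|\le C\tau^{-n_2}\varepsilon\Lambda^{-1}.$$

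The tensor $w^0\otimes w^0-\frac12\sum_ja_j^2\,d_j\otimes d_j$ is a finite sum of terms
$$\tfrac12a_ja_l\cos\big(\lambda(\xi_j\pm\xi_l)\cdot x\big)\,d_j\otimes d_l.$$
In each of them $\xi_j\pm\xi_l\ne0$, because the lengths $|\xi_j|$ are distinct. After one integration by parts, the integral of each such term against $D\varphi$ is bounded by
$$C\lambda^{-1}\|a_ja_l\|_{C^1}\|\Phi\|_{C^2}\le C\tau^{-n_2}\varepsilon\Lambda^{-1}.$$
Using (4.2) and $I:D\varphi=2\nabla\cdot\varphi=0$, we deduce that
$$\Big|\iint W\cdot(w\cdot\nabla)\Phi-\iint R:D\varphi\Big|\le C\tau^{-n_2}\varepsilon\Lambda^{-1}\le\varepsilon e^{-s}.$$
Insert this in (4.10), use (3.15), and take the supremum over $\Phi$. We obtain
$$\|Y(2\tau)\|_{\mathbb V}\le3\varepsilon e^{-s}.\tag{4.11}$$

**Step 5: the remainder.** The function $U=W+Y+E$ solves (2.1) if $E(0)=0$ and $E$ solves the linear system with force
$$-F_*-B(W+Y,E)-B(E,W+Y)-B(E,E),$$
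where
$$F_*=B(W,Y)+B(Y,W)+B(Y,Y)+\mathbf 1_{(\tau,2\tau)}B(W,W).$$
By (4.5), (4.8) and (4.9), we have $\|F_*\|_{L^2L^2}\le C\varepsilon^{6/5}$ and $\|W+Y\|_X\le C\varepsilon^{2/5}$. By (2.2) and (2.3), the contraction principle gives such an $E$, with $\|E\|_X\le C\varepsilon^{6/5}$.

Thus $\|U\|_X\le C\varepsilon^{2/5}\le\varepsilon^{1/3}$. Finally, since $\varepsilon^{1/5}\le e^{-s}$,
$$\|U(2\tau)\|_{\mathbb V}\le C\varepsilon^2+3\varepsilon e^{-s}+C\varepsilon^{6/5}\le\varepsilon e^{-s/2}.\qquad∎$$

## 5. Iteration and proofs of the theorems

**Lemma 11.** *Let $k\in\mathbb N$ and $0<\gamma<1/2$. There is $C_{k,\gamma}$ with the following property. Suppose that $[t_0,t_0+T']\subset[0,T_0]$ and*
$$\|U(t_0)\|_{\mathbb V}\le\varepsilon,\qquad0<\varepsilon\le\exp(-C_{k,\gamma}/T'^m).$$
*For every $\varepsilon'>0$ there are $t_1\in(t_0,t_0+T')$ and $g,h\in C_c^\infty(\omega\times(t_0,t_1))$ such that the solution of the equation in (2.1) satisfies*
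$$\|U(t_1)\|_{\mathbb V}\le\varepsilon',\qquad\|U\|_{X(t_0,t_1)}\le2\varepsilon^{1/3},\qquad\|(g,h)\|_{C^k}\le\varepsilon^\gamma.$$
*If $\bar y\equiv0$, the last bound can be replaced by $\exp(C_{k,\gamma}/T'^m)\,\varepsilon^{1/2}$.*

*Proof.* Set
$$\kappa=\min\Big\{\frac1{30b},\frac{1/2-\gamma}{(k+4)b}\Big\},\qquad q=1+\frac\kappa2,\qquad\tau_n=\frac{T'}2(1-q^{-1/m})q^{-n/m}.$$
Then $\sum_{n\ge0}2\tau_n=T'$. Let $C_*$ be given by Proposition 10. For $C_{k,\gamma}$ large, the hypothesis implies $\kappa\log(1/\varepsilon)\ge C_*\tau_0^{-m}$.

For the general bound take $s_0=\kappa\log(1/\varepsilon)$. For the bound with $\bar y\equiv0$ take $s_0=C_*\tau_0^{-m}$. Put
$$s_n=q^ns_0,\qquad\varepsilon_n=\varepsilon e^{-(s_n-s_0)/\kappa}.$$
The quantities $s_n\tau_n^m$ and $\varepsilon_ne^{s_n/\kappa}$ do not depend on $n$, and $\varepsilon_{n+1}=\varepsilon_ne^{-s_n/2}$. So Proposition 10 applies successively on adjacent intervals of lengths $2\tau_n$, in case (i) or case (ii) respectively. Stop at the first $n\ge1$ with $\varepsilon_n\le\varepsilon'$.

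For large $C_*$ we have $\varepsilon_{n+1}\le\varepsilon_n/8$, so $\|U\|_X\le\sum\varepsilon_n^{1/3}\le2\varepsilon^{1/3}$. The controls of different steps have disjoint supports. Since $(k+4)b\le1/(2\kappa)$, their $C^k$ norms are at most
$$\varepsilon_n^{1/2}e^{(k+4)bs_n}\le\varepsilon^{1/2}e^{(k+4)bs_0}.$$
The two choices of $s_0$ give the two stated bounds. ∎

**Proof of Theorem 4.** We may assume $\varepsilon>0$. Put $T'_l=2^{-l-2}T$ for $l\ge0$, and
$$\delta_0=\varepsilon,\qquad\delta_l=\min\big\{2^{-l}\varepsilon^4,\ \exp\big(-C_{k+l,1/4}/(T'_l)^m\big)\big\}\quad(l\ge1).$$
Apply Lemma 11 repeatedly. Stage $l$ lasts less than $T'_l$ and reduces the bound on $\|U\|_{\mathbb V}$ from $\delta_l$ to $\delta_{l+1}$. Stage $0$ uses the parameters $(k,\gamma)$, and stage $l\ge1$ uses $(k+l,1/4)$.

The stages accumulate at a time $T^*\le T/2$. At stage $l\ge1$ the controls have $C^{k+l}$ norm at most $2^{-l/4}\varepsilon$. Hence all derivatives of $g$ and $h$ tend to zero uniformly as $t\uparrow T^*$. Extended by zero, $g$ and $h$ are smooth. Their supports lie in a fixed compact subset of $\omega\times(0,T)$, because the spatial cutoff in $\chi_1$ can be taken the same at every step. They obey the $C^k$ bound of stage $0$.

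Moreover, $\|U\|_{X(0,T^*)}\le2\sum_l\delta_l^{1/3}\le C\varepsilon^{1/3}$, and $U(t)\to0$ in $\mathbb V$ as $t\uparrow T^*$. The extension of $U$ by zero is the required solution. ∎

We now use two classical properties of strong solutions with smooth forces. For Navier–Stokes see [12, 20, 21]. The same proofs apply to the Boussinesq system, which has the same abstract form with an additional bounded linear term.

- **Stability.** Initial data which are $\mathbb V$-close to those of a strong solution generate a strong solution on the same interval, with Lipschitz dependence in $X$.
- **Smoothing.** A strong solution is smooth on $\overline\Omega\times(0,T]$. Its $C^k$ norm on $\overline\Omega\times[T/2,T]$ is bounded in terms of its $X$ norm and the $C^{k'}$ norm of the forces, for some $k'=k'(k)$. We take $k'\ge k+2$.

**Proof of Theorem 1.** Use no control on $[0,T/2]$. By stability, the distance to $\bar U=(\bar y,\bar\theta)$ at time $T/2$ is at most $C\varepsilon$ in $\mathbb V$. By smoothing, $\bar U$ is smooth on $\overline\Omega\times[T/2,T]$.

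Apply Theorem 4 from time $T/2$, on an interval of length $\min\{1,T/2\}$, with $\beta=1$, $\mathbf e=\mathbf e_N$, and $k'$ in place of $k$. Afterwards use no control. We obtain $g,h\in C_c^\infty(\omega\times(T/2,T))$ with $\|(g,h)\|_{C^{k'}}\le C\varepsilon^\gamma$, and a strong solution of
$$y_t-\Delta y+(y\cdot\nabla)y+\nabla p=(\tilde\theta+g)\mathbf e_N+f,\qquad\tilde\theta_t-\Delta\tilde\theta+y\cdot\nabla\tilde\theta=f_0+h.$$
This solution starts at $(y^0,\theta^0)$, equals $\bar U$ at time $T$, and is bounded in $X$ uniformly for $\varepsilon\le\delta$. Define
$$\theta=\tilde\theta+g,\qquad v=h+g_t-\Delta g+y\cdot\nabla g.$$
Then $(y,\theta)$ solves (1.1), with the same initial, final and boundary values as $(y,\tilde\theta)$. By smoothing, $y$ is smooth and uniformly bounded in $C^k$ on the support of $g$. Hence $v\in C_c^\infty(\omega\times(0,T))$ and $\|v\|_{C^k}\le C\varepsilon^\gamma$. ∎

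**Proof of Theorem 2.** Again use no control on $[0,T/2]$. Then apply Theorem 4 with $\beta=0$, $\bar\theta=0$ and zero initial temperature. The velocity equation in (2.1) does not involve $\vartheta$ or $h$. It is the equation for $y-\bar y$ with control $g\mathbf e$. Take $v=g$. ∎

## 6. Proof of Proposition 3

(a) The Dirichlet Laplacian of the ball has eigenfunctions $\varrho(|x|)x_j$, $j=1,2,3$, with a common eigenvalue $\mu_0$. Put
$$\varphi_0=\varrho(|x|)(-x_2,x_1,0).$$
Then $\varphi_0\in V$, $-\Delta\varphi_0=\mu_0\varphi_0$ and $\varphi_0\cdot\mathbf e_3=0$. Testing the velocity equation with $\varphi_0$ gives
$$\frac d{dt}\big(e^{\mu_0t}\langle y,\varphi_0\rangle\big)=e^{\mu_0t}\int_\Omega y\cdot(y\cdot\nabla)\varphi_0\,dx.$$
If $y(0)=\varepsilon\varphi_0$ and $y(T)=0$, it follows that $\varepsilon\le C\|y\|^2_{L^2(Q)}$.

The energy estimates give $\|\theta\|_{L^2(Q)}\le C\|v\|_{L^2}$, and then $\|y\|_{L^2(Q)}\le C(\varepsilon+\|v\|_{L^2})$. Thus $\varepsilon\le C\varepsilon^2+C\|v\|_{L^2}^2$, which proves (a). The same test function shows that the system linearized at zero is not null controllable.

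(b) For a strong solution with $v=0$ we have $\|\theta_t-\Delta\theta\|\le\|y(t)\|_{L^\infty}\|\nabla\theta\|$, and $\|y(\cdot)\|_{L^\infty}\in L^2(0,T)$. Under these conditions, the backward uniqueness theorem of Bardos and Tartar [2] shows that $\theta(T)=0$ implies $\theta^0=0$. ∎
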